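\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathfrak I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Tan}{Tan}

\begin{document}

\title[Rigidity of mirror systems]{Rigidity of mirror systems and two-term spectral asymptotics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite systems of mirrors in $\R^d$ or $\Sph^d$, $d\ge3$, that act as an isometry on a set of lines of positive measure. The number of mirrors is arbitrary, and each is smooth and either flat or has nondegenerate second fundamental form. Every such system is built from flat mirrors, reflections that are immediately undone, and the commutation of reflections in confocal quadrics. It follows that smooth, strongly convex spherical domains satisfy the two-term Weyl law with no dynamical hypothesis, although this law fails for the hemisphere. We also show that an arbitrarily narrow beam determines the non-quadric mirrors it has met, and that such systems cannot be invisible.
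\end{abstract}

\maketitle

\section{Introduction and main results}

In 1913 Weyl \cite{We} predicted the second term in the asymptotic distribution of Laplace eigenvalues. Let $\Omega$ be a bounded domain with smooth boundary in $\R^d$ or in the unit sphere $\Sph^d$, and let $N(\lambda,-\Delta^\#_\Omega)$ count its Dirichlet ($\#={\rm D}$) or Neumann ($\#={\rm N}$) eigenvalues below $\lambda$. The prediction reads
\begin{equation}\label{eq:weyl}
N(\lambda,-\Delta_\Omega^\#)=L^{\rm sc}_{0,d}|\Omega|\lambda^{\frac d2}\mp\frac14L^{\rm sc}_{0,d-1}\mathcal H^{d-1}(\partial\Omega)\lambda^{\frac{d-1}2}+o(\lambda^{\frac{d-1}2}),
\end{equation}
with the minus sign for $\#={\rm D}$ and with $L^{\rm sc}_{0,d}=(4\pi)^{-d/2}/\Gamma(1+d/2)$. Ivrii \cite{Iv} proved \eqref{eq:weyl} whenever the periodic billiard trajectories in $\Omega$ have measure zero; see also \cite{SV}. Frank and Larson \cite{FL} showed that in $\R^d$ this hypothesis can be dropped, even for Lipschitz domains, if one passes to Riesz means of any positive order.

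For the counting function on the sphere the hypothesis cannot be dropped. The hemisphere violates \eqref{eq:weyl}. Curved boundaries can also carry open sets of periodic trajectories, since a reflection may be undone by an antipodal copy of the mirror. To decide which spherical domains satisfy Ivrii's hypothesis, one has to know \emph{which} compositions of reflections can be trivial. We answer this question in dimensions $d\geq3$, under a curvature assumption.

By a line in $\Sph^d$ we mean a great circle, and when describing mirrors we identify antipodal points. A \emph{mirror system} along a line $l_0$ is a sequence of germs of smooth hypersurfaces $(M_i,x_i)$, $1\le i\le k$, such that $l_{i-1}$ meets $M_i$ transversally at $x_i$. Here $l_i=s_il_{i-1}$, and $s_i$ is the reflection in the tangent hyperplane at $x_i$. We impose no condition on the order of the points along the lines. The system induces a germ $\Phi$, at $l_0$, of a map on the space of lines.

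Throughout, mirrors are identified with their Taylor series. Thus a mirror is \emph{flat}, or is a \emph{quadric}, if it has contact of infinite order with a hyperplane or a quadric. It is \emph{nondegenerate} if its second fundamental form at $x_i$ is nondegenerate.

A flat mirror can be \emph{unfolded}: one deletes it and reflects all later mirrors in it. We call a block of consecutive mirrors \emph{trivial} in the following two cases.
\begin{enumerate}
\item[(T1)] It consists of two reflections at the same point of the same mirror.
\item[(T2)] It consists of confocal quadrics, and each of them is met equally often from either side.
\end{enumerate}
The side from which $\{Q=0\}$ is met is the sign of $dQ(v)$, where the incoming velocity $v$ is transported through the system by the reflections. It is classical that trivial blocks act as the identity. Our first main result says that there are no other relations.

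\begin{theorem}\label{thm:main}
Let $d\ge3$ and consider a system of flat or nondegenerate mirrors in $\R^d$ or $\Sph^d$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Phi$ agrees to infinite order at $l_0$ with a rational map.
\item[(b)] $\Phi$ agrees to infinite order at $l_0$ with the isometry $s_k\cdots s_1$.
\item[(c)] After the flat mirrors are unfolded, the system can be reduced to the empty one by repeatedly deleting trivial blocks.
\end{enumerate}
\end{theorem}

If $\Phi$ coincides with an isometry on a set of positive measure, then (a) holds at every density point of this set. Infinite order cannot be replaced by a fixed finite order, because compositions of many reflections are very flexible; compare \cite{Ca,Gl3}.

The closest predecessors of Theorem \ref{thm:main} are two results of Glutsyuk on four reflections. He classified planar complex billiards with an open set of quadrilateral orbits \cite{Gl1}, and he proved that commuting strictly convex billiards in space forms of dimension $d\ge3$ are confocal \cite{Gl2}.

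Our second main result is the spectral consequence on the sphere.

\begin{theorem}\label{thm:sphere}
Let $d\ge3$ and let $\Omega\subset\Sph^d$ be a domain with smooth boundary whose second fundamental form is nondegenerate almost everywhere. Assume one of the following.
\begin{enumerate}
\item[(a)] $\Omega$ is convex and its closure lies in an open hemisphere.
\item[(b)] $\Omega$ contains no great circle, $\mathcal H^{d-1}(\partial\Omega\cap(-\partial\Omega))=0$, and $\partial\Omega$ has contact of infinite order with a quadric only on a null set.
\end{enumerate}
Then the periodic billiard trajectories have measure zero, and \eqref{eq:weyl} holds for both boundary conditions.
\end{theorem}

For earlier work on the sphere, which concerns triangular orbits and counterexamples, see \cite{BKNZ,Gu}.

\subsection*{Further consequences}

Theorem \ref{thm:main} is also a uniqueness theorem for an inverse problem with arbitrarily little data.

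\begin{corollary}\label{cor:inverse}
Let $d\geq3$ and consider two systems of nondegenerate, non-quadric mirrors along the same line, in each of which consecutive reflection points are distinct. If their maps $\Phi$ agree to infinite order, then the systems have the same reflection points and the same mirrors.
\end{corollary}

This should be compared with \cite{NS}, where unions of strictly convex obstacles are recovered from the scattering data of almost all rays.

In $\R^d$ the relations in Theorem \ref{thm:main} cannot be realized by a light ray. We call a system \emph{physical} if $k\ge1$ and each $x_{i+1}$ lies strictly ahead of $x_i$ on the reflected ray.

\begin{corollary}\label{cor:euclid}
For a physical system of flat or nondegenerate mirrors in $\R^d$, $d\ge3$, the map $\Phi$ does not agree with the identity to infinite order.
\end{corollary}

Consider smooth boundaries whose second fundamental form is nondegenerate or zero almost everywhere. For these the corollary proves Plakhov's conjecture \cite{Pl} that invisible rays have measure zero. It also verifies Ivrii's hypothesis, and hence gives \eqref{eq:weyl}, for the corresponding Euclidean domains. Published results on that hypothesis include period three \cite{Ry,Vo}, period four in the plane \cite{GK}, generic domains \cite{PS} and analytic convex domains \cite{SV}.

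We state plainly what is not proved here. We do not treat $d=2$, or mirrors such as cones and cylinders, which satisfy additional relations. Unlike \cite{FL}, we need smooth boundaries, so we do not settle \eqref{eq:weyl} for Lipschitz domains.

\subsection*{Ideas of the proof}

We regard the reflection points as functions of the initial line and study the fields that they generate. The central assertion is that, in the absence of trivial blocks, each new reflection point is as independent of the earlier ones as it can be. In a shortest counterexample the first and the last mirror are linked. Their tangent lines, along which the reflection points branch, must then correspond to each other. We show that such a correspondence descends to a single reflection. There it forces a mirror to have a caustic, and a version of Berger's theorem \cite{Be} produces confocal quadrics.

\subsection*{Organization}

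Part 1 concerns a single reflection or a single confocal block. Section \ref{sec:fields} introduces the fields and Section \ref{sec:local} contains the geometry. Part 2 concerns long systems. The independence statement is formulated in Section \ref{sec:free} and proved in Sections \ref{sec:trans} and \ref{sec:alg}. The main results are deduced in Section \ref{sec:proofs}.

\part{One reflection}

\section{Rays, vertices and their fields}\label{sec:fields}

Put $n=d-1\ge2$. In both geometries the lines are projective lines. We complexify, and represent points by vectors in $\C^{d+1}$ and hyperplanes by linear forms. The metric is encoded in the form $\E(\Pi,\Pi)=\varepsilon\Pi_0^2+\Pi_1^2+\dots+\Pi_d^2$, where $\varepsilon=0$ for $\R^d$ and $\varepsilon=1$ for $\Sph^d$. If $\E(T,T)=1$, the reflection in the hyperplane $T$ is
\begin{equation}\label{eq:refl}
y\mapsto y-2T(y)\,\E T .
\end{equation}
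We write $\Gr$ for the Grassmannian of lines and use a generic affine chart.

We shall often use the following fact \cite[Chapter II, \S1]{Ko}. If a subfield $P$ of a field is stable under certain derivations, then $P$ and the constants of these derivations are linearly disjoint over the constants of $P$.

Let $\mathcal U$ be an algebraic closure of the fraction field of $\C[[z_1,\dots,z_{2n}]]$. Its constants are $\C$. A \emph{ray} is a line $l=\{(q+tp,t)\}$ with $q,p\in\mathcal U^n$ such that $(q,p)$ has nonzero Jacobian. We put $F_l=\C(q,p)$. A field containing $F_l$ is \emph{differential} if it is stable under $\partial_q$ and $\partial_p$. This does not depend on which ray defined over the field is used.

A \emph{vertex} on $l$ is a point $x=(q+tp,t)$ with
\begin{equation}\label{eq:burgers}
D_at=0,\qquad D_a:=\partial_{p_a}-t\,\partial_{q_a},\qquad 1\le a\le n .
\end{equation}
Equivalently, $dx$ has rank $n$ and its image $T$ is transversal to $l$. Thus $n$ of the coordinates of $x$, together with $p$, form a coordinate system, and the remaining coordinate does not depend on $p$.

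Let $K_x$ be the field generated over $\C$ by $x$ and all derivatives of this remaining coordinate. We think of $K_x$ as the \emph{mirror} of $x$. It is annihilated by the $D_a$, the $p_a$ are algebraically independent over it, and
$$V_x:=K_x(p)$$
is the differential field generated by $F_l$ and $t$. Reflecting $l$ in $T$ gives another ray with the same vertex and the same field $V_x$.

A mirror system gives a sequence of rays and vertices by Taylor expansion in the initial line. From now on all mirrors come from real nondegenerate ones. In particular, $\E(T,T)\ne0$ and the second fundamental form $\II$ is nondegenerate. A vertex and its mirror are \emph{algebraic} if $x$ lies on an algebraic hypersurface over $\C$, or equivalently if $t$ is algebraic over $F_l$. Otherwise they are \emph{transcendental}.

\begin{lemma}\label{lem:two}
Let $x\ne x^*$ be vertices on one ray, with $x^*$ transcendental. Then $t^*$ is transcendental over $V_x$.
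\end{lemma}

\begin{proof}
Since $D_a-D_a^*=(t^*-t)\partial_{q_a}$, the independent coordinates of $x$ and those of $x^*$ together form a coordinate system. The derivatives with respect to the former annihilate $x^*$, preserve $K_x$, and have only complex constants in $K_x$. Hence $K_x$ and $\C(x^*)$ are linearly disjoint over $\C$. So $x^*$ has transcendence degree $d$ over $K_x$, whereas $V_x$ has transcendence degree $n$ over $K_x$.
\end{proof}

This proof is valid in any ambient differential field.

\begin{lemma}\label{lem:dich}
Let $x$ be a vertex on $l$ and let $F_l\subset P\subset\mathcal U$ be a differential field over which $t$ is transcendental. Then $V_x$ and $P$ are linearly disjoint over $F_l$. In particular, $V_x/F_l$ is a regular extension if $x$ is transcendental.
\end{lemma}

\begin{proof}
On $P(t)$ we treat $q,p,t$ as independent variables and pass to the coordinates $(x,p)$. The dual derivations are $\partial_{x_1},\dots,\partial_{x_d}$ and the restrictions of the $D_a$. Let $C\subset P(t)$ be the constants of the $D_a$. We claim that $C=\C(x)$.

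For $f\in C$ put $\rho(\zeta)=\sum_\alpha\partial_x^\alpha f\,\zeta^\alpha/\alpha!\in C[[\zeta]]$. Then $\rho(sp,s)$ is the Taylor series of $f(t+s)$, so it is rational in $s$. By linear algebra it is rational over the field $C(p)$ containing its coefficients. Since the $p_a$ are algebraically independent over $C$, we get $\rho\in C(\zeta)$.

The rational function $Y\mapsto\rho(Y-x)$ is annihilated when $\partial_{x_i}$ acts on its coefficients. It is therefore defined over $\C$. Its value at $Y=x$ is $f$, which proves the claim.

It follows that $K_x$ and $P(t)$ are linearly disjoint over $\C(x)$. Hence $V_x$ and $P(t)$ are linearly disjoint over $F_l(t)$, and the first assertion follows. For the second, take for $P$ the algebraic closure of $F_l$.
\end{proof}

\subsection*{Generic germs}
Embed $K_x$ in an algebraically closed field $\Bbbk$. Taylor's formula gives a formal hypersurface $N$ over $\Bbbk$, the \emph{generic germ} of the mirror. For any direction $v$, the field $V_x$ embeds in the field of formal meromorphic functions on $N\times\PP^n$ at $(x,v)$. If $N$ lies on a quadric over $\Bbbk$, then $x$ lies on a quadric over $\C$, by linear disjointness from constants.

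The local arguments below use only differentiation, the implicit function theorem and unique factorization. They apply to these germs, and we phrase them in geometric language.

\section{Grazing lines and caustics}\label{sec:local}

\subsection{Main results of this section}

Let $N$ be a mirror. On $N\times\PP^n$ we have the reflection $R$ and the map $\pi$ to $\Gr$. We call $(x,v)$ a \emph{regular grazing point} if $v$ is tangent to $N$ and $\II(v,v)\ne0$. There $\pi$ is a fold. Its local deck involution $\iota$ passes to the second intersection point, and $\beta=\iota R$ is the billiard map. If $N$ is a quadric, $\iota$ and $\beta$ are birational.

Objects depending only on the incoming line are invariant under $\iota$. Those depending only on the outgoing line are invariant under $R\iota R$. An object with both properties is therefore invariant under $\beta^2$.

\begin{lemma}\label{lem:unip}
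Let $\mathcal O$ be the formal local ring at a regular grazing point, and let $r\ne0$. Consider an ideal of $\mathcal O$, an element of its fraction field, or a homogeneous ideal of fibrewise polynomial functions on the cotangent bundle. If it is invariant under $\beta^r$, then it is invariant under $\beta$.
\end{lemma}

\begin{proof}
Both $\iota$ and $R$ fix the grazing hypersurface pointwise and act by $-1$ on its normal bundle. So $d\beta$ is unipotent, and $\beta$ acts unipotently on each space of jets of functions or tensors. On such a space $\beta=\exp(r^{-1}\log\beta^r)$ is a polynomial in $\beta^r$. Submodules of finite free $\mathcal O$-modules are closed, so the claim follows for them. For a fraction $a/b$ use the submodule $\{(f,g):af=bg\}$ of $\mathcal O^2$.
\end{proof}

For a point $y$ and a hyperplane $\Pi$ with $y\in l\subset\Pi$, let $\xi(y,\Pi)=\Pi(dy)\in T_l^*\Gr$. We call these covectors \emph{decomposable}. They are the tensors of rank one, and in coordinates they have the form $e\cdot(dq+t\,dp)$, with $t=\infty$ allowed. The lines tangent to a mirror $M$ form a hypersurface $\Tan M$ with conormal $\xi(y,T_yM)$.

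A smooth quadric is described by its dual quadratic form $\Q$ on hyperplanes. The quadrics \emph{confocal} with it are those given by $\Q+t\E$.

\begin{lemma}\label{lem:berger}
Let $N,M$ be germs of mirrors. Consider the pairs $(x,y)\in N\times M$ with $x\in T_yM$, near a pair for which $x\neq y$ and the line $xy$ is transversal to $N$. Suppose that reflection at $x$ always carries $\xi(y,T_yM)$ to a decomposable covector. Then $N$ and $M$ are confocal quadrics.
\end{lemma}

Now let $M$ be algebraic of degree $m$. Then $\Tan M$ is irreducible, with an equation $\Theta_M$ in Pl\"ucker coordinates. The Galois group of the $m$ points of $l\cap M$ is doubly transitive and contains a transposition, so it is $S_m$. We denote their discriminant by $\Delta_M\in\C(\Gr)^*$; it is defined up to squares. It has odd order along $\Tan M$ and even order along $\Tan M'$ for every other algebraic mirror $M'$. We write $f\sim g$ if $fg$ is a square in the field under consideration.

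\begin{proposition}\label{prop:nonquadric}
Let $x$ be a vertex on a non-quadric mirror $N$, with incoming ray $l$ and outgoing ray $l'$. Let $\Delta\in F_l^*$ have odd order along $\Tan M$ for an algebraic mirror $M$.
\begin{enumerate}
\item[(a)] If $N$ is transcendental, then $\Delta\notin F_{l'}^*V_x^{*2}$.
\item[(b)] Let $N$ be algebraic, and let $g_1,\dots,g_m$ be the conjugates of $\Delta$ in the normal closure of $V_x/F_{l'}$. If $M\ne N$, then $g_1g_2\not\sim1$. If $\Delta=\Delta_N$, then $g_1g_2\not\sim1$ and $g_1g_2g_3\not\sim1$.
\end{enumerate}
\end{proposition}

The analogue for quadrics is Proposition \ref{prop:run} below.

\subsubsection*{Historical remarks}
For real caustics Lemma \ref{lem:berger} is due to Berger \cite{Be}, and on the sphere to Glutsyuk \cite{Gl2}. We include a proof because we need it for complex formal germs. The pair of involutions is standard in the theory of glancing rays \cite{Me}. The analysis of inflection points is inspired by its role in the algebraic Birkhoff conjecture \cite{BM}.

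\subsection{Proof of Lemma \ref{lem:berger}}

Write $\Pi=T_yM$ and $T=T_xN$, normalized by $\E(\Pi,\Pi)=\E(T,T)=1$. We first note that $M$ is confocal with the quadric $\Q$ as soon as
\begin{equation}\label{eq:pole}
\Q\Pi\in\operatorname{span}(y,\E\Pi)\qquad\text{for all }y\in M .
\end{equation}
Indeed, $d\Pi$ annihilates $y$ and $\E\Pi$. So $\Q(\Pi,\Pi)$ is a constant $-t$, and the dual hypersurface of $M$ is $\{\Q+t\E=0\}$.

Let $y'$ be given by \eqref{eq:refl}. The hypothesis says that $\Pi(dy)=\Pi'(dy'+\mu\,dx)$ for some $\Pi'$ and $\mu$, where $dy$ is arbitrary and $dx$ is tangent to $N$. Taking $dx=0$ shows that $\Pi'$ is the reflection of $\Pi$. Taking $dy=0$ and $\Pi(dx)=0$ gives
$$\E(\Pi,T)\,dT(y)=T(y)\,\E(\Pi,dT).$$
Hence, for fixed $y$, the ratio $\kappa=\E(\Pi,T)/T(y)$ is constant along $N\cap\Pi$. All tangent hyperplanes of $N$ along this section therefore contain the fixed point $\zeta=\E\Pi-\kappa y$, which satisfies $\Pi(\zeta)=1$.

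Let $\eta$ be the covector on $N$ induced by $\Pi$, and put $u=\II^{-1}\eta$ and $\lambda=\II(u,u)$. Regarded as a tangent vector at $x$, the point $\zeta$ is $\II$-orthogonal to $\ker\eta$. So $u=\lambda\zeta$ and $\lambda\neq0$.

If $y$ varies with $x$ fixed, then $d\Pi(\zeta)=0$, and hence $d\lambda=0$. Thus $\lambda=\lambda(x)$. In this variation $\Pi$ has $n-1$ degrees of freedom, and $\eta$ determines $\Pi$ up to two choices. So $u$ fills an open part of the quadric $\II(u,u)=\lambda(x)$.

Next keep $y$ fixed and differentiate in a direction $w\in\ker\eta$. Since $\Pi$ is totally geodesic, $\nabla_w\eta$ is a multiple of $\II(w,\cdot)$, which annihilates $u$. With $C=\nabla\II$ we obtain
$$\lambda\,C(w,u,u)+d\lambda(w)\,\II(u,u)=0\qquad\text{whenever }\II(u,w)=0 .$$
This identity is homogeneous in $u$, so it holds on the whole irreducible variety $\{(u,w):\II(u,w)=0\}$. Taking $w=u$ shows that $C(u,u,u)$ is divisible by $\II(u,u)$. By the theorem of Maschke, Pick and Berwald, a nondegenerate hypersurface of dimension at least two with this property is a quadric; see \cite{NP}. The proof of that theorem is a differential computation, valid for formal germs.

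If $M\ne N$, the section $N\cap\Pi$ spans $\Pi$ for generic $y$. Then $\zeta$ is the pole of $\Pi$, which is \eqref{eq:pole}. \qed

\subsection{Proof of Proposition \ref{prop:nonquadric}}

Let $\Lambda_M$ be the closure of $\{(y,T_yM)\}$. On it $\Pi(dy)=0$. Consequently, any family of lines in $\Tan M$ has, at its generic point, a conormal $\xi(y,\Pi)$ with $(y,\Pi)\in\Lambda_M$.

Similarly, suppose that the generic line of a family has a multiple intersection point $y$ with an algebraic hypersurface. Then the family has a conormal $\xi(y,\Pi)$ for some $\Pi$. If $y$ is singular, it moves in a set of dimension at most $n-1$, and we choose $\Pi$ to contain the line and the tangent space of this set.

\emph{Step 1: Flexes.} A \emph{flex} is a tangent line with $\II(v,v)=0$ and $C(v,v,v)\ne0$. By the theorem just quoted, flexes exist at the generic point of $N$. They form a family of dimension $2n-2$. We claim that its only decomposable conormal is $\xi(x,T)$.

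Write $N$ as the graph of a function $f$ over $T$. The family has the tangent vectors $(\delta x,\delta v)$ with
$$\delta x\in T,\qquad \delta v_{\rm vert}=f''(\delta x,v),\qquad 2f''(v,\delta v_T)+f'''(\delta x,v,v)=0 .$$
Suppose that $e\cdot(\delta x+t\,\delta v)$ vanishes on all of them, where $e\cdot v=0$. With $\delta x$ parallel to $v$, every $\delta v\in T$ occurs. So $t=0$ or $e$ annihilates $T$. Since every $\delta x\in T$ occurs, each of these alternatives implies the other. This proves the claim.

In particular, the generic flex is not in $\Tan M$ if $M\ne N$. If $N$ is algebraic, the generic flex meets $N$ transversally away from $x$.

\emph{Step 2: Common tangents.} Let $M\ne N$. We claim that $\Tan M$ contains a regular grazing line at the generic point $x$ of $N$. Otherwise the zeros of $\Theta_M$ in the space $\PP^{n-1}$ of tangent directions lie on the quadric $\{\II=0\}$. We show that they then exhaust this quadric, contrary to Step 1. For $n\ge3$ this holds because the quadric is irreducible.

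For $n=2$ we need two distinct zeros. The plane $T$ depends on two parameters and is not tangent to $M$. So it contains no line of $M$ and no curve of singular points of $M$. Take a component $\Gamma$ of $M\cap T$. Its dual curve has degree at least two and consists of lines in $\Tan M$. Since $x\notin\Gamma$, biduality shows that the pencil at $x$ is not tangent to any branch of the dual curve. It therefore meets that curve in at least two points.

Let $Z$ be a component of the family of these common tangents; it has dimension $2n-2$. If $N$ is algebraic, we claim that the generic line of $Z$ meets $N$ transversally away from $x$. The family $Z$ has conormals $\xi(x,T)$ and $\xi(y,\Pi)$ with $(y,\Pi)\in\Lambda_M$.

If $(y,\Pi)$ were not generic in $\Lambda_M$, then by counting dimensions $Z$ would contain all lines through $y$ in $\Pi$. This would force $T=\Pi$, although $T$ depends on $n$ parameters. So $(y,\Pi)$ is generic, and thus $y\notin N$ and $\Pi\ne T$. The two covectors then span the conormal space, and their span contains no further decomposable direction. This proves the claim.

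\emph{Step 3: The case $M\ne N$.} Suppose that the assertion fails, and work at the point found in Step 2. In case (b) all points of $l'\cap N$ are regular functions there, and $R\iota R$ exchanges two of them. So in both cases the square class of $\Delta$ is invariant under $\iota$ and $R\iota R$.

Hence $\beta^2$ permutes the finitely many prime divisors of $\mathcal O$ along which $\Delta$ has odd order. One of these is a component $H$ of $\pi^{-1}\Tan M$; by Step 1 it is not the grazing hypersurface. Lemma \ref{lem:unip} gives $\beta H=H$, so $RH=\iota H\subset\pi^{-1}\Tan M$. By Lemma \ref{lem:berger}, $N$ is a quadric, a contradiction.

\emph{Step 4: The case $\Delta=\Delta_N$.} Near a generic flex write $N$ as a graph $f(u,w)$, where $u$ is the coordinate along the flex and $f(u,0)=u^3+O(u^4)$. Nearby lines, with an ordering of their three nearby intersection points, form a smooth germ. By Step 1 the normal closure embeds in its function field.

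Restrict to the lines $(u,0,au+b)$. Their intersection points satisfy, to leading order,
$$u_3=-u_1-u_2,\qquad a=u_1^2+u_1u_2+u_2^2 .$$
Up to third-order terms, the line reflected at $u_i$ has direction $(1,0,a')$ with $a'=6u_i^2-a$. Its other two nearby intersection points $u_i+s$ solve $s^2+3u_is+3u_i^2-a'=0$, to the same accuracy. So, up to squares, $g_i$ is a regular function with leading part $21u_i^2-4a$. These leading parts are
$$17u_1^2-4u_1u_2-4u_2^2,\quad 17u_2^2-4u_1u_2-4u_1^2,\quad 17u_1^2+38u_1u_2+17u_2^2 .$$
They are squarefree and pairwise coprime. Hence no nonempty product of $g_1,g_2,g_3$ is a square. \qed

\subsection{Confocal quadrics}

Let $\Theta_t(l)$ be the determinant of $\Q+t\E$ on the hyperplanes containing $l$. It is a quadratic form in Pl\"ucker coordinates that vanishes on the tangent lines. We regard such polynomials as functions of a point $y\in l$ and a velocity $v$. If $L(y)$ is the matrix of $\Q$ on the hyperplanes through $y$, in an orthonormal frame, then
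$$\Theta_t=v\cdot\operatorname{adj}(L(y)+t)v=t^n\,v\cdot v+t^{n-1}J+\dots,\qquad J=v\cdot(\operatorname{tr}L-L)v .$$

We use two classical facts.
\begin{enumerate}
\item[(i)] The $\Theta_t$ Poisson commute and are preserved by reflection in each quadric of the family \cite{Mo,Ve}.
\item[(ii)] Successive reflections in two confocal quadrics can be performed in the opposite order with the same result, and the four tangent hyperplanes belong to a pencil. This is the double reflection theorem; see \cite{CCS} and \cite[Section 3]{DR}.
\end{enumerate}

Let $A_1,\dots,A_s$ be distinct quadrics of the family, with parameters $t_j$, and let $W$ be the function field of $\{(l,w):w_j^2=\Theta_{t_j}(l),\ 1\le j\le s\}$. The two points of $l\cap A_j$ correspond to $\pm w_j$, since $w_j$ is a constant multiple of the derivative along $v$ of the equation of $A_j$. Let $\iota_j$ change the sign of $w_j$. Let $\beta_j$ reflect $l$ at the point selected by $w_j$, keeping $w$ fixed. Then
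$$\iota_j\beta_j\iota_j=\beta_j^{-1},\qquad\iota_i\beta_j=\beta_j\iota_i,\qquad\beta_i\beta_j=\beta_j\beta_i\qquad(i\ne j).$$
The last identity is (ii); the signs are identified by restricting to $w_i=0$ and to $w_j=0$.

The two products of hyperplane reflections in (ii) also coincide. Indeed, they are rotations about a common axis that move a generic line to the same position. These identities extend from generic confocal families to all of them by continuity.

Thus a block of confocal reflections acts as $\prod\beta_j^{r_j}$. A block of type (T2) is one with all $r_j=0$, and its hyperplane reflections multiply to the identity. Any other confocal block will be called a \emph{run}. For a run we retain only the quadrics with $r_j\ne0$.

The field $W$ of a run has Galois group $(\mathbb Z/2)^s$ over the incoming ray, generated by the $\iota_j$. It has the same group over the outgoing ray, generated by $\iota_j'=\iota_j\beta_j^{2r_j}$. A \emph{discriminant} of the run is a nonempty product of distinct $\Delta_{A_j}$.

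\begin{lemma}\label{lem:integral}
Let $N$ be a quadric and $M$ an algebraic mirror. Suppose that $\Theta_M$ divides a homogeneous polynomial $G\ne0$ that is preserved by reflection in $N$. Then $M$ is confocal with $N$.
\end{lemma}

\begin{proof}
Let $N$ correspond to $t=0$, and assume $M\ne N$. At a line tangent to $M$ at $y$, the Hamiltonian field of $\Theta_M$ turns $v$ towards the normal of $M$. Suppose that $\{\Theta_0,\Theta_M\}$ or $\{J,\Theta_M\}$ vanishes on $\Tan M$. Then this normal is an eigenvector of $L(y)$, which is \eqref{eq:pole}, and we are done.

Since $G(x,v)$ is even in the normal component of $v$ for $x\in N$, the bracket $\{\Theta_0,G\}$ vanishes on $\Tan N$. The Pl\"ucker coordinates are the momenta of the Killing fields, so this bracket is a polynomial of degree $\deg G+1$. Hence $\{\Theta_0,G\}=\Theta_0G_1$, where $G_1$ has degree $\deg G-1$ and is again preserved by the reflection. Iterating, we see that $G$ is a polynomial in time along the flow of $\Theta_0$.

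On real lines with unit speed this flow has bounded orbits in two cases. The first is the sphere. The second is a central Euclidean quadric, where $L=a-yy^T$ with $a$ diagonal, and $J=\operatorname{tr}a-v\cdot av-|y\wedge v|^2$ is proper. In these cases $\{\Theta_0,G\}=0$, so $\{\Theta_0,\Theta_M\}$ vanishes on $\Tan M$.

For a paraboloid, $L=a+ye_d^T+e_dy^T$ with $a$ diagonal and $ae_d=0$. On the space $\{v\cdot v=1,\ y\cdot v=0\}$ of oriented lines one finds
$$J=\operatorname{tr}a+\Bigl(2y+\nabla_v\frac{v\cdot av}{1+v_d}\Bigr)\cdot(e_d-v_dv).$$
The field $e_d-v_dv$ generates dilations in stereographic coordinates. So the flow of $J$ is a birational action of $\C^*$. Its lift to $\{w^2=\Theta_0\}$ commutes with $\iota$ and $R$.

Let $D$ be a component of the set of oriented tangent lines of $M$. If $D$ is invariant under this action, we are done. Otherwise the hypersurface $\{(l,\varrho):\varrho\cdot l\in D\}$ is defined by a monic polynomial in $\varrho$ whose coefficients are rational functions of $l$. This polynomial divides the numerator of the $\beta$-invariant function $G(\varrho\cdot l)$, so it is fixed by a power of $\beta$. By Lemma \ref{lem:unip} it is fixed by $\beta$, and hence by $R$. Thus $R$ preserves $\pi^{-1}D$, and Lemma \ref{lem:berger} applies.
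\end{proof}

\begin{proposition}\label{prop:run}
Let $\Delta$ be a function of the incoming ray of a run. Assume that it has odd order along $\Tan M$, where the algebraic mirror $M$ is not in the confocal family of the run. Put $u=\Delta\cdot(\Delta\circ\iota_1')\in W$.
\begin{enumerate}
\item[(a)] $u\not\sim1$.
\item[(b)] $u\not\sim\Delta'$ whenever $\Delta'$ is a discriminant of a run from another family, evaluated on the outgoing ray.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Write $N=A_1$ and $\beta=\beta_1$. If $u\sim1$, then $\Delta\cdot(\Delta\circ\beta^{2r_1})$ is a square in $W$. In $\C(N\times\PP^n)$ it is therefore equivalent to a product of some of the $\Delta_{A_j}$, whose classes are $\beta$-invariant. So $\Delta\circ\beta^{4r_1}\sim\Delta$ in that field, and $\iota$ and $R$ permute the finitely many classes of the $\Delta\circ\beta^i$.

Let $G$ be the reduced equation of the union of those divisors of $\Gr$ over which one of these classes has odd order. A divisor of $N\times\PP^n$ that dominates $N$ is not contracted by $\pi$. Apart from the grazing divisor, it is also unramified. Hence, for generic $x\in N$, the divisor of $G(x,\cdot)$ is $R$-invariant, and the reflection preserves $G^2$. Since $\Theta_M$ divides $G$, this contradicts Lemma \ref{lem:integral}.

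(b) Suppose that $u\sim\Delta'$. If $s\ge2$, then $u$ is fixed by $\iota_2$. So $\Delta'\cdot(\Delta'\circ\iota_2)\sim1$, contrary to (a) for the reversed run.

If $s=1$, then $u$ is a norm from the extension given by $\sqrt{\Delta_N}$. It has odd order along $\Tan A$ for a quadric $A\ne N$. Hence $\Tan A$ splits in this extension, so $\Delta_N$ is a square on $\Tan A$. But for generic $y\in A$, the restriction of $\Theta_0(y,\cdot)$ to $T_yA$ is a nondegenerate quadratic form in $n\ge2$ variables. Such a form is not a square.
\end{proof}

\part{Many reflections}

\section{Independence of reflection points}\label{sec:free}

Consider a system of nondegenerate mirrors without trivial blocks. We divide it into \emph{syllables} $X_i$, which are the maximal runs and the single non-quadric vertices. Let $X_i$ lie between the rays $l_{i-1}$ and $l_i$, and put $F_i=F_{l_i}$. Let $V_i\supset F_{i-1},F_i$ be its field, that is, $W$ or $V_x$. We write
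$$P_{a,b}=V_a\cdots V_b,\qquad P_{a,a-1}=F_{a-1}.$$

Two neighbouring syllables are \emph{repeated} if they are vertices on the same algebraic mirror. These vertices are distinct, and the mirror has degree $m\ge3$. Runs count as algebraic syllables, and the discriminant of a vertex on an algebraic mirror $M$ is $\Delta_M$.

A \emph{chain} is a sequence of consecutive syllables, read in either direction. For an algebraic syllable at an end of a chain, $\tilde V_i$ denotes the normal closure of $V_i$ over the field of the inner ray. For a transcendental syllable we put $\tilde V_i=V_i$.

\begin{proposition}\label{prop:free}
Let $X_0,\dots,X_{b+1}$ be a chain and $P=P_{1,b}$. Then $\tilde V_0P$ and $\tilde V_{b+1}P$ are linearly disjoint over $P$, unless $b=0$ and the two syllables are repeated.
\end{proposition}

We record three consequences. They hold once the proposition is known for a chain $X_0,\dots,X_b$ and its subchains.
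\begin{enumerate}
\item[(F1)] If $X_0$ is transcendental, then $V_0$ is linearly disjoint from $P_{1,b}$ over $F_0$. Otherwise $\tilde V_0P_{1,b}/P_{1,b}$ has the full group $S_m$ or $(\mathbb Z/2)^s$, except that the group is the stabilizer $S_{m-1}$ if $X_0,X_1$ are repeated. This remains true after adjoining $\tilde V_b$, unless $b=1$ and the syllables are repeated.
\item[(F2)] $V_0\cap P_{1,b}=F_0$. In the repeated case this holds because two point stabilizers generate $S_m$.
\item[(F3)] Suppose that a non-square of one of the base fields in (F1) becomes a square after adjoining $V_0$. Then it is equivalent to a discriminant of $X_0$, and $X_0$ is a run or a repeated cubic. Indeed, in all other cases the extension is regular, or has degree at least three and no intermediate field.
\end{enumerate}

We prove Proposition \ref{prop:free} by induction on $b$, so (F1)--(F3) are available for all shorter chains. If exactly one end is transcendental, then one extension is regular and the other is algebraic, and there is nothing to prove. The other two cases occupy the next two sections.

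\section{Chains with transcendental ends}\label{sec:trans}

A transcendental vertex branches along a moving family of hypersurfaces in $\Gr$. We describe their conormals in a way that is unaffected by algebraic extensions.

Let $F_l\subset P\subset Q$ be differential fields. Let $\Bbbk$ be an algebraically closed field with $2n-1$ commuting $\C$-linear derivations, and equip the Puiseux field $\Bbbk\{\tau\}=\bigcup_e\Bbbk((\tau^{1/e}))$ with these and with $\partial_\tau$. An \emph{expansion} of $Q/P$ is a $\C$-embedding $\sigma:Q\to\Bbbk\{\tau\}$ with the following properties: $\sigma P\subset\Bbbk[[\tau]]$, the Jacobian of $\sigma(q,p)$ is a unit, and $\sigma$ commutes with $\partial_q,\partial_p$. Setting $\tau=0$ embeds $P$ in $\Bbbk$, and $d\tau$ gives a covector $(\xi_q,\xi_p)\in\Bbbk^{2n}$.

We call $\sigma$ \emph{branched} if $\gamma\sigma Q$ is not algebraic over $\sigma Q$ for some automorphism $\gamma$ of $\Bbbk\{\tau\}$ over $\Bbbk((\tau))$. Let $\I(Q/P)\subset P[\xi]$ be the ideal generated by the homogeneous polynomials that vanish on the covectors of all branched expansions.

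As an ideal on the cotangent space, $\I(Q/P)$ does not depend on the ray used as coordinates. It depends on $Q$ only through its algebraic closure, because expansions extend to that closure.

\begin{lemma}\label{lem:branch}
Let $y$ be a transcendental vertex on $l$ with mirror $M$, and put $\I=\I(V_y/F_l)$.
\begin{enumerate}
\item[(a)] All zeros of $\I$ are decomposable.
\item[(b)] The generic line of $\Tan M$ is a generic point of $\Gr$ over $\C$, and $\I$ vanishes on the conormals of $\Tan M$.
\item[(c)] If a differential field $P$ is linearly disjoint from $V_y$ over $F_l$, then $\I(PV_y/P)=P\cdot\I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two}, an expansion of $V_y/F_l$ is branched if and only if the series of $t$ contains a non-integer power of $\tau$.

(a) Replacing $t$ by $1/t$ and exchanging $p$ and $q$ preserves \eqref{eq:burgers}. So we may assume that $t$ has no negative powers. Let $t_0$ be its constant term and $\alpha$ its smallest non-integer exponent. The coefficient of $\tau^{\alpha-1}$ in \eqref{eq:burgers} gives $\xi_p=t_0\xi_q$. So $\I$ contains the $2\times2$ minors of $(\xi_q,\xi_p)$.

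(b) Suppose that $\Tan M$ were a germ of an algebraic hypersurface. Its conormal would exhibit $y$ as a rational map of rank $n$ on it, so $M$ would be algebraic. This proves the first assertion.

Take formal coordinates $(z',\tau)$ at a generic tangent line such that $\Tan M=\{\tau=0\}$. The two nearby points of $l\cap M$ are distinct conjugate power series in $z'$ and $\sqrt\tau$. They define a branched expansion whose covector is the conormal.

(c) A branched expansion of $PV_y/P$ restricts to a branched expansion of $V_y/F_l$. This gives the inclusion $\supset$.

Conversely, let $\sigma$ be a branched expansion of $V_y/F_l$ over $\Bbbk$. Write $z=(q,p)$ and $\bar z=\sigma z|_{\tau=0}$. The derivations of $\Bbbk$ extend to $\Bbbk\otimes_{F_l}P$ by the chain rule, and they preserve its minimal primes. Let $\Bbbk'$ be the algebraic closure of the residue field at such a prime. Extend $\sigma$ from $F_l$ to $P$ by
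$$\sigma f=\sum_\alpha\frac{\partial_z^\alpha f}{\alpha!}\,(\sigma z-\bar z)^\alpha\in\Bbbk'[[\tau]].$$

A transcendence basis of $P/F_l$ has residues that are algebraically independent over $\Bbbk$. So $\sigma P$ is algebraically independent of $\Bbbk\{\tau\}$ over $\sigma F_l$. Since $P\otimes_{F_l}V_y$ is a domain, we obtain an expansion of $PV_y/P$ with the same covector. By the same independence it is branched.

An element of $\I(PV_y/P)$ therefore vanishes at this covector modulo every minimal prime of the reduced ring $\Bbbk\otimes_{F_l}P$. Hence its components in a basis of $P/F_l$ vanish there, and so they belong to $\I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free} for transcendental ends]
For $b=0$ use Lemmas \ref{lem:two} and \ref{lem:dich}. Let $b\ge1$ and suppose that the assertion fails. By Lemma \ref{lem:dich}, applied at both ends, $PV_0$ and $PV_{b+1}$ have the same algebraic closure. By Lemma \ref{lem:branch}(c),
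$$P\cdot\I(V_0/F_0)=P\cdot\I(V_{b+1}/F_b).$$
In the coordinates of $l_1$, this ideal is defined over both $V_1$ and $P_{2,b}$. By (F2) it is defined over $F_1$.

Let $N$ be the mirror of $X_1$, or the quadric $A_1$ if $X_1$ is a run. The pullback of $\I(V_0/F_0)$ to $N\times\PP^n$ is then invariant under $\beta^2$, or under $\beta^{2r_1}$. By Lemma \ref{lem:unip} it is invariant under $\beta$, and hence under $R$.

Let $M$ be the mirror of $X_0$. Its generic tangent line defines an embedding of $F_0$ in an algebraically closed field. Extend this embedding to the field of a vertex on $N$. There are at least two choices, so we can ensure that the vertex is not the point of tangency.

By Lemma \ref{lem:branch}(a) and (b), the resulting generic germs satisfy the hypothesis of Lemma \ref{lem:berger}. So $M$ is a quadric, a contradiction.
\end{proof}

\section{Chains with algebraic ends}\label{sec:alg}

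Every nontrivial quotient of $S_m$ or $(\mathbb Z/2)^s$ has a subgroup of index two. So if Proposition \ref{prop:free} fails for algebraic ends, the two Galois extensions share a quadratic subfield. That is,
\begin{equation}\label{eq:link}
\Delta\sim\Delta'\qquad\text{in }P_{1,b}
\end{equation}
for discriminants $\Delta\in F_0$ of $X_0$ and $\Delta'\in F_b$ of $X_{b+1}$.

For $b=0$ this is impossible unless the syllables are repeated, as one sees from the orders along the divisors $\Tan M$. For $b=1$ it contradicts Proposition \ref{prop:nonquadric} or \ref{prop:run}(a). For $b\geq2$ it is excluded by the following statement, which therefore completes the proof of Proposition \ref{prop:free}.

\begin{proposition}\label{prop:descent}
Let $b\ge2$, and let $X_0,\dots,X_b$ be a chain for which, together with its subchains, Proposition \ref{prop:free} holds. If $\Delta\in F_0$ is a discriminant of $X_0$ and $f\in V_b^*$, then $\Delta\not\sim f$ in $P_{1,b}$.
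\end{proposition}

We first show how square classes descend when there are at least three conjugates.

\begin{lemma}\label{lem:three}
In such a chain, suppose that $X_1$ is a single algebraic vertex with at least three conjugates over $P_{2,b}$. Let $g\in P_{1,j}^*$, where $1\le j\le b$, and let $g_1,g_2,g_3,\dots$ be the corresponding conjugates of $g$. If $g_1g_2$ is a square in $\tilde V_1P_{2,b}$, then it is a square in $\tilde V_1P_{2,j}$.
\end{lemma}

\begin{proof}
Otherwise let $c>j$ be the first index for which it is a square in $\tilde V_1P_{2,c}$. By (F3), $g_1g_2\sim\Delta'$ in $\tilde V_1P_{2,c-1}$ for some $\Delta'\in F_{c-1}$. By (F1) we may permute the conjugates while fixing $\Delta'$. So also $g_2g_3\sim\Delta'$ and $g_1g_3\sim\Delta'$. Multiplying the three relations gives $\Delta'\sim1$, contrary to the choice of $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
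We argue by induction on $b$, and suppose that $\Delta\sim f$.

\emph{Case 1: $X_1$ is transcendental.} The field $V_1$ is linearly disjoint over $F_1$ from the algebraic closure of $P_{2,b}$, and $\Delta$ is a square in their compositum. So either $\Delta$ is a square in $V_1$, or $V_1(\sqrt\Delta)$ is not regular over $F_1$. In both cases $\Delta\in F_1^*V_1^{*2}$, contrary to Proposition \ref{prop:nonquadric}(a).

\emph{Case 2: $X_1$ is an algebraic vertex with at least three conjugates over $P_{2,b}$.} All conjugates of $\Delta$ are equivalent to $f$. So Lemma \ref{lem:three}, with $j=1$, contradicts Proposition \ref{prop:nonquadric}(b).

\emph{Case 3: $X_1$ is a run.} The involution $\iota_1'$ extends to $P_{1,b}$ so as to fix $P_{2,b}$. So $u=\Delta\cdot(\Delta\circ\iota_1')\in V_1$ is a square in $P_{1,c}$ for some smallest $c\le b$. By Proposition \ref{prop:run} and (F3), we have $c\ge3$, and $u$ is equivalent in $P_{1,c-1}$ to a discriminant of $X_c$. This contradicts the induction hypothesis for the shorter chain $X_c,\dots,X_1$.

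\emph{Case 4: $X_1$ and $X_2$ lie on the same cubic $N$.} Let $x_1,x_2,x_3$ be the points of $l_1\cap N$, the first two being $X_1$ and $X_2$. Let $g_i$ be the value of $\Delta$ on the reflection of $l_1$ at $x_i$. Thus $g_1\sim f$.

Taking norms, we see that $g_1g_3\in V_2$ is a square in $P_{2,c}$ for some smallest $c\le b$. By Proposition \ref{prop:nonquadric}(b), $c\ge3$. So $g_1g_3$ is equivalent in $P_{2,c-1}$ to a discriminant $\Delta'$ of $X_c$. If $c\ge4$, this contradicts the induction hypothesis for $X_c,\dots,X_2$. Hence $c=3$, and $X_3$ is a run or a vertex on $N$.

Define $g_i'$ from $\Delta'$ in the same way as $g_i$ from $\Delta$. In $\tilde V_1$ we have $g_1g_3\sim g_2'$ and, by symmetry, $g_2g_3\sim g_1'$. Therefore $(g_1g_1')(g_2g_2')\sim1$. If $\Delta$ and $\Delta'$ were different discriminants, then $\Delta\Delta'$ would have odd order along $\Tan M$ for some $M\ne N$. This would contradict Proposition \ref{prop:nonquadric}(b).

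So the discriminants coincide, and $g_1g_2g_3\sim1$. By the same proposition $\Delta'\ne\Delta_N$. Thus $X_3$ is a run.

Choose $y\in V_2\sqrt{\Delta'}$ with $y^2=g_1g_3$, and put
$$h_\pm=g_1+g_3\pm2y=(g_1\pm y)^2/g_1\in P_{2,3}.$$
Then $h_+h_-=(g_1-g_3)^2$ is nonzero and is equivalent in $V_2$ to $\Delta_N(l_1)$. We have $h_+\sim f$ in $P_{1,b}=P_{2,b}(\sqrt{\Delta_N(l_1)})$. So one of $h_\pm$, say $h_+$, is equivalent to $f$ already in $P_{2,b}$.

Since $X_3$ is a run, $X_2$ has three conjugates over $P_{3,b}$. By Lemma \ref{lem:three}, the product of two conjugates of $h_+$ is a square in $\tilde V_2V_3$. This field has an automorphism that fixes $\tilde V_2$ and changes the sign of $\sqrt{\Delta'}$. So the same holds for $h_-$, and hence for $\Delta_N(l_1)$.

By Lemma \ref{lem:three} once more, the product of two conjugates of $\Delta_N(l_1)$ is a square in $\tilde V_2$. This contradicts Proposition \ref{prop:nonquadric}(b).
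\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Unfolding a flat mirror composes $\Phi$ and $s_k\cdots s_1$ with the same isometry. Deleting a trivial block changes neither of them. So (c) implies (b), and (b) clearly implies (a).

Assume (a). Unfold the flat mirrors and delete trivial blocks for as long as possible. Suppose that syllables $X_1,\dots,X_b$ remain, with $b\ge1$. By (a), $F_b\subset F_0$. So (F2) gives
$$F_b\subset V_b\cap P_{1,b-1}=F_{b-1}.$$
Read $X_b$ backwards. Every rational function of its incoming ray is then a function of its outgoing ray. Such a function is invariant under a nonzero power of the billiard map of one of its mirrors. By Lemma \ref{lem:unip} it is invariant under $R$. This is impossible, since $R$ moves the generic line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Trajectories that graze the boundary, or have infinitely many reflections in finite time, have measure zero \cite{SV}. Suppose that the remaining periodic trajectories have positive measure. Since $\Omega$ contains no great circle, a set of them of positive measure has the same number $k\ge1$ of reflections.

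The billiard map preserves a smooth measure, so almost every trajectory avoids any given null subset of $\partial\Omega$. We choose a density point of our set at which all reflection points are nondegenerate. In case (b) we also require that they avoid the two null sets in the hypothesis.

For the corresponding mirror system, $\Phi$ equals the identity to infinite order. By Theorem \ref{thm:main} the system contains a trivial block.

This block is not of type (T1), because consecutive reflection points are neither equal nor antipodal. In case (b) there are no quadrics, so it is not of type (T2).

In case (a), a quadric that osculates $\partial\Omega$ has a definite second fundamental form. We may therefore write it as $\{Q=0\}$ with $Q$ of signature $(d,1)$, and then its convex side is $\{Q<0\}$. The trajectory always arrives from this side, so $dQ(v)>0$ at every reflection in this quadric. Again (T2) is impossible.

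Hence the periodic trajectories have measure zero, and Ivrii's theorem gives \eqref{eq:weyl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inverse}]
Follow the first system by the second in reverse order, and apply Theorem \ref{thm:main}. At every stage the only possible trivial block is of type (T1) and lies at the junction. So the two systems cancel mirror by mirror.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
Let $v$ be the incoming unit velocity, and let $\ell$ be the length of the path from $x_1$ to $x_k$. Unfolding the path shows that $s_k\cdots s_1$ maps $x_1+\ell v$ to $x_k$.

If $\Phi$ were the identity to infinite order, Theorem \ref{thm:main} would give $s_k\cdots s_1=\mathrm{id}$. Then $k\ge2$ and $x_k=x_1+\ell v$, so the path is a straight segment in the direction $v$. This contradicts the transversal reflection at $x_1$.
\end{proof}

The statements about invisible and periodic rays that follow Corollary \ref{cor:euclid} are obtained by taking density points, as in the proof of Theorem \ref{thm:sphere}. Here one uses that the boundary is flat, in our sense, at every density point of the set where its second fundamental form vanishes.

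\end{document}
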